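\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\numberwithin{equation}{section}

\begin{document}

\title{Classification of multi-breathers and high order rogue waves for the nonlinear Schr\"odinger equation on elliptic and finite-gap backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feng, Ling and Takahashi constructed multi-breathers and high order rogue waves of the focusing nonlinear Schr\"odinger equation on elliptic backgrounds, and found the asymptotics of breathers with distinct velocities. We prove that the Darboux construction is complete, on a finite-gap background of any genus. A smooth solution which is bounded together with its $x$-derivative is a multi-breather if and only if its distance to the family of backgrounds is $o(r^{-2})$ along a dense set of rays in the $(x,t)$ plane. Here $r$ is the distance from the origin, and equal velocities, infinite velocities and multiple poles are allowed. The rate is sharp: $o$ cannot be replaced by $O$. The solution is a finite superposition of breathers and rogue waves of arbitrary orders if and only if its deviation along a dense set of rays is $r^{-2}$ times an almost periodic function, up to $o(r^{-2})$. No smallness, periodicity or spectral assumption is imposed on the solution.
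\end{abstract}

\maketitle

\section{Introduction}

The focusing nonlinear Schr\"odinger equation (NLSE)
\begin{equation}\label{nls}
\ii\psi_t+\tfrac12\psi_{xx}+|\psi|^2\psi=0
\end{equation}
governs the envelope of weakly nonlinear waves in water, optical fibres and plasmas. Its plane and periodic waves are modulationally unstable, and they carry localized structures known as breathers and rogue waves. Exact formulas for these structures come from degenerating algebro-geometric solutions \cite{BBEIM} or from the Darboux transformation \cite{MS}. Both methods start from spectral data, so neither tells us whether other localized solutions exist.

We begin with what is known on periodic backgrounds. Chen and Pelinovsky \cite{CP} obtained rogue waves on the dn and cn waves. Feng, Ling and Takahashi \cite{FLT} gave determinant formulas for multi-breathers and high order rogue waves on every elliptic background. They also showed that breathers with simple poles and distinct finite velocities separate as $t\to\pm\infty$. The localization of rogue waves was related to modulational instability in \cite{CPW,LS}. Recently Shi and Feng \cite{SF} derived solitons and high order rogue waves on elliptic backgrounds from the KP--Toda hierarchy. Solitons and their phase shifts on finite-gap backgrounds of other equations are treated in \cite{BJT,EMT}. These works construct solutions and then describe them.

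Results in the opposite direction are known for constant backgrounds. Liu and Wei \cite{LW} classified the multiple-end solutions of the elliptic sine-Gordon equation. Friederich \cite{Fr} characterized the non-dispersive solutions of the KdV and modified KdV equations. For the NLSE with zero background, C\^ote and Friederich \cite{CF} proved that a multi-soliton is unique among the solutions converging to a given sum of solitons like a high power of $1/t$. We know of no such result for the NLSE on an elliptic background. One difficulty is that Akhmediev breathers do not decay in $x$ and rogue waves decay slowly, so the usual scattering theory at a fixed time does not cover the whole family.

In this work we turn the construction of \cite{FLT} into a classification, in any genus. Let $d(x,t)$ be the distance from $\psi$ and finitely many of its $x$-derivatives to the corresponding values of the backgrounds. Assume that $\psi$ is smooth and that $\psi,\psi_x$ are bounded. Our main results are the following.
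\begin{itemize}
\item $\psi$ is a multi-breather if and only if $r^2d\to0$ along a dense set of rays (Theorem \ref{thm:breather}). The decay is then exponential in all but finitely many directions.
\item $\psi$ is a finite superposition of breathers and rogue waves if and only if it has an almost periodic inverse-square tail along a dense set of rays (Theorem \ref{thm:mixed}).
\end{itemize}
The number of breathers, their shapes and their velocities are not prescribed. Nothing except boundedness is assumed between the rays.

The new part of the argument is the construction of a meromorphic function on the spectral curve from Jost solutions along rays. In particular, we show that decay along the ray of a given group velocity forces the reflection to vanish at the corresponding spectral point. Several tools are borrowed. The simultaneous use of both Lax equations goes back to Fokas \cite{Fo}. We describe Darboux transformations by modules in the spirit of Segal and Wilson \cite{SW}, and use the matrix formula of Sakhnovich \cite{Sa}. The removal of multiple roots from a polynomial Lax matrix is familiar from the theory of bubbletons \cite{HKS}.

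Section \ref{s2} collects the properties of the backgrounds. Section \ref{s3} gives the asymptotics of their Darboux transforms. In Sections \ref{s4} and \ref{s5} we construct the Weyl function of a general solution and continue it to the whole curve. The classification and some examples are in Section \ref{s6}, and Section \ref{s7} discusses the remaining questions. The facts on Darboux transformations that we use are in the Appendix.

\section{The finite-gap solutions of NLSE and the Lax pair}\label{s2}

We write $z=(x,t)$. Equation \eqref{nls} is the compatibility condition of
\begin{equation}\label{lax}
\Phi_x=U\Phi,\quad \Phi_t=V\Phi,\qquad U=-\ii\lambda\sigma_3+\ii Q,\quad V=\lambda U+V_0,
\end{equation}
where
\[
\sigma_3=\diag(1,-1),\qquad Q=\begin{bmatrix}0&\psi\\ \psi^*&0\end{bmatrix},\qquad V_0=\tfrac12\sigma_3(\ii Q^2-Q_x).
\]
The fundamental matrix $\Phi(z;\lambda)$ with $\Phi(0;\lambda)=\I$ is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$.

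\subsection{The backgrounds}
Fix $g\ge0$ and distinct points $b_0,\dots,b_g$ in the upper half-plane $\C_+$. Let $\Gamma$ be the affine curve
\[
y^2=R(\lambda):=\prod_{j=0}^g(\lambda-b_j)(\lambda-b_j^*).
\]
For $P=(\lambda,y)$ put $\hat P=(\lambda,-y)$. The compact curve $\overline\Gamma$ has two more points $\infty_\pm$, at which $y\sim\pm\lambda^{g+1}$.

Let $\mathcal T$ be the set of traceless polynomial matrices
\[
L(\lambda)=-\ii\sigma_3\lambda^{g+1}+\cdots,\qquad L(\lambda^*)^\dag=-L(\lambda),\qquad \det L=R .
\]
Such a matrix never vanishes, because $R$ has simple zeros. We use two standard facts \cite{BBEIM,GH,Pr}. In them $y$ is expanded at $\infty_+$, and $(\cdot)_+$ is the polynomial part.
\begin{itemize}
\item[(F1)] $\mathcal T$ is a smooth torus of dimension $g+1$. The flows $\partial_{s_j}L=[A_j,L]$, with $A_j=(\lambda^jL/y)_+$ and $0\le j\le g+2$, commute and define a transitive action $\tau\mapsto\tau+s$ of $\R^{g+3}$ on $\mathcal T$. The equations $\partial_{s_j}\Phi=A_j\Phi$ are compatible.
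\item[(F2)] Suppose a formal series $H=-\ii\sigma_3+O(\lambda^{-1})$ satisfies $H_x=[U,H]$ and $H^2=-\I$. Then its coefficient of $\lambda^{-n}$ is a universal polynomial in $\psi,\psi^*$ and their $x$-derivatives of order less than $n$. For $n=1,2$ the coefficients are $\ii Q$ and $V_0$.
\end{itemize}
We write $L(\tau;\lambda)$ for the matrix of a point $\tau\in\mathcal T$, and put $s_1=x$, $s_2=t$. Along the orbit $\tau+z$, the matrices $A_1,A_2$ are the matrices $U,V$ of a solution $u_\tau(z)$ of \eqref{nls}. These solutions are the \emph{backgrounds}. They are plane waves for $g=0$. For $g=1$ they are the translates and phase rotations of a dn, cn or nontrivial-phase wave.

Applying (F2) to $L/y$ gives the following criterion.
\begin{itemize}
\item[(F3)] If $L(z)\in\mathcal T$ satisfies $L_x=[U,L]$ and $L_t=[V,L]$ for a solution $\psi$, then $\psi$ is a background.
\end{itemize}

\subsection{The Floquet solutions}
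At every $P\in\Gamma$ the eigenvalue $-\ii y$ of $L(\tau;\lambda)$ has a one-dimensional eigenspace. The stabilizer of $\tau$ in $\R^{g+3}$ acts on this line, through $\Phi$, by a character. Locally in $P$ this character is the exponential of a linear function on $\R^{g+3}$ with holomorphic coefficients. Dividing by this exponential, we find that the Lax pair of $u_\tau$ has the solution
\begin{equation}\label{floquet}
F(\tau+z;P)\,\ee^{\ii\Theta(z;P)},\qquad \Theta(z;P)=p(P)x+\Omega(P)t .
\end{equation}
Here $F$ is a nonzero eigenvector, smooth on $\mathcal T$ and locally holomorphic in $P$. The functions $p,\Omega$ are determined up to real constants. Hence the differentials $\dd p,\dd\Omega$ and the harmonic function
\[
h(z;P)=\Im\Theta(z;P)
\]
are single-valued on $\Gamma$.

Wronskians of solutions are constant, so $\Theta(z;P)+\Theta(z;\hat P)$ is real and locally independent of $P$. Thus $h(z;\hat P)=-h(z;P)$. The set
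\[
\mathcal N=\{P\in\Gamma:\ \Im p(P)=\Im\Omega(P)=0\}
\]
therefore contains the branch points. By unitarity it also contains the points with real $\lambda$.

Near $\infty_+$ we have $A_j=\lambda^jL/y+O(\lambda^{-1})$, and the eigenvector is a multiple of $(1,O(\lambda^{-1}))^\T$. So the first component of the solution has logarithmic $s_j$-derivative $-\ii\lambda^j+O(\lambda^{-1})$. The point $\infty_-$ is similar. We can therefore take $F$ holomorphic at $\infty_\pm$, with
\begin{equation}\label{infty}
F(\tau;\infty_+)=(1,0)^\T,\quad F(\tau;\infty_-)=(0,1)^\T,\quad \Theta=\mp(\lambda x+\lambda^2t)+O(\lambda^{-1}).
\end{equation}

Near a branch point let $k$ be a local coordinate such that $P\mapsto\hat P$ is $k\mapsto-k$. For a unit vector $\theta=(\theta_x,\theta_t)$ we can write
\begin{equation}\label{branch}
F=F_e+\ii kF_o,\qquad \Theta(\theta;P)=\omega+\kappa(k),
\end{equation}
where $F_e,F_o$ are holomorphic in $\lambda$, $\omega$ is real and $\kappa$ is odd. Differentiating $LF=-\ii yF$ at $k=0$ gives $LF_o=-y'(0)F_e\ne0$, while $LF_e=0$. So $F_e$ and $F_o$ are independent. We call the branch point \emph{regular} if $\dd p$ and $\dd\Omega$ do not both vanish there. In that case $\kappa'(0)\neq0$ for all but at most two directions $\theta$.

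\begin{definition}
A point $\lambda\in\C_+$ is a \emph{breather parameter} if the points $P$ above it are not in $\mathcal N$. Its \emph{axis} is the line $h(z;P)=0$. A \emph{rogue parameter} is a regular branch point in $\C_+$. A \emph{multi-breather} is obtained from a background by finitely many elementary Darboux transformations \eqref{dt}, possibly none, at breather parameters. Parameters may be repeated.
\end{definition}

The velocity of a breather is $-\Im\Omega/\Im p$. It is infinite for Akhmediev breathers.

\begin{remark}\label{r:reg}
For $g=1$, $L$ is a combination $A_2+c_1A_1+c_0A_0$ with real constants, and $A_0=-\ii\sigma_3$. This gives $\dd\Omega+c_1\dd p=-\dd y$. For $g=0$ we get $\dd p=-\dd y$. So all branch points are regular when $g\le1$. In any genus $\dd p=q(\lambda)\dd\lambda/y$ with a real polynomial $q$ of degree $g+1$. Since $q$ cannot vanish at all $2g+2$ branch points, a rogue parameter always exists.
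\end{remark}

\subsection{The distance to the backgrounds}
For a smooth solution $\psi$ put
\[
J\psi=(\psi,\psi_x,\dots,\partial_x^{g+2}\psi),\qquad \mathcal J=\{Ju_\tau(0):\tau\in\mathcal T\},\qquad d(z)=\dist(J\psi(z),\mathcal J).
\]
By (F2), $L$ is a polynomial in the first $g+1$ entries of $Ju_\tau(0)$ and their conjugates. So these entries embed $\mathcal T$ in $\C^{g+1}$. Hence there is a smooth map $\pi$ from a neighbourhood of $\mathcal J$ to $\mathcal T$ which depends only on these entries and satisfies $\pi(Ju_\tau(0))=\tau$.

\begin{definition}
The solution $\psi$ has an \emph{inverse-square tail} in the direction $\theta$ if
\begin{equation}\label{tail}
J\psi(r\theta)=\xi(r)+r^{-2}w(r)+o(r^{-2}),\qquad r\to+\infty,
\end{equation}
where $\xi(r)\in\mathcal J$ is arbitrary and $w$ is almost periodic in the sense of Bohr.
\end{definition}

The case $w=0$ is the condition $r^2d(r\theta)\to0$.

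\section{Asymptotic analysis of multi-breathers and rogue waves}\label{s3}

Let $\psi$ be a finite Darboux transform of $u_{\tau_0}$. Let $\lambda_j$ be its distinct parameters and $n_j$ their multiplicities, and let $\Delta$ be a union of small discs around them. As recalled in the Appendix, the rows of the Darboux matrix $T(z;\lambda)$ generate a module $W(z)$ of row vectors holomorphic in $\Delta$. We have $W(z)\Phi(z;\cdot)=W(0)$, where $\Phi$ belongs to $u_{\tau_0}$. The vector $J\psi(z)$ is a smooth function of $\tau_0+z$ and $W(z)$.

Multiplication by $F(\tau_0+z;P)$ identifies row vectors with holomorphic functions on the part of $\Gamma$ above $\Delta$. Let $\mathcal W(z)$ be the image of $W(z)$. By \eqref{floquet},
\begin{equation}\label{flow}
J\psi(z)=\mathcal D(\tau_0+z,\mathcal W(z)),\qquad \mathcal W(z)=\ee^{-\ii\Theta(z;\cdot)}\,\mathcal W(0),
\end{equation}
where $\mathcal D$ is smooth.

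Suppose that $\mathcal W(0)$ is an ideal, that is, closed under multiplication by $y$. Then $\mathcal W(z)$ is constant and $WL\subset W$. So $TLT^{-1}$ has no poles in $\C_+$, and by symmetry it has none at all. It belongs to $\mathcal T$, and the transformed solution is a background by (F3). In particular $\mathcal D(\tau,\mathcal W)\in\mathcal J$ for every ideal $\mathcal W$.

It remains to find the rate at which $\mathcal W(z)$ approaches the ideals. The module is the direct sum of its parts above the discs, which we treat separately.

\subsection{Breather parameters}
Put $k=\lambda-\lambda_j$. Order the two points $P_j,\hat P_j$ above $\lambda_j$ so that $h(z;P_j)\ge0$. Functions on the two sheets are pairs of functions of $k$. The module $\mathcal W(0)$ has generators $(k^a,f)$ and $(0,k^b)$, where $a+b=n_j$ and $f$ is a polynomial of degree less than $b$. By \eqref{flow}, $\mathcal W(z)$ has generators of the same form, with $f$ replaced by
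\[
f\,\ee^{\ii\Theta(z;P)-\ii\Theta(z;\hat P)}\pmod{k^b}.
\]
The coefficients of this polynomial are
\begin{equation}\label{expo}
O\big((1+|z|)^{n_j-1}\ee^{-2|h(z;P_j)|}\big).
\end{equation}
For $f=0$ the module is an ideal, which depends only on the ordering of the sheets.

\subsection{Rogue parameters}
Put $k^2=\lambda-\lambda_j$ and $n=n_j$. Take $z=r\theta$ with $a=\kappa'(0)\ne0$. The module has codimension $n$ and contains all multiples of $k^{2n}$, so we work modulo $k^{2n}$. Let $\Sigma_r$ be the substitution $k\mapsto k/r$. Then
\[
\Sigma_r\mathcal W(r\theta)=\ee^{-\ii r\kappa(k/r)}\,\Sigma_r\mathcal W(0).
\]
This family of subspaces is holomorphic in $1/r$ at zero. Its value there is $\ee^{-\ii ak}\mathcal W_0$, where $\mathcal W_0$ is spanned by the lowest order monomials of the elements of $\mathcal W(0)$. The space $\mathcal W_0$ is defined by the vanishing of $n$ Taylor coefficients.

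The limit contains no nonzero polynomial $q=\sum_{i<n}q_ik^i$. Indeed, the coefficient of $k^l$ in $\ee^{\ii ak}q$ is
\[
\frac{(\ii a)^l}{l!}\sum_{i<n}q_i(\ii a)^{-i}\,l(l-1)\cdots(l-i+1),
\]
and the sum is a polynomial in $l$ of degree less than $n$. If it vanishes for $n$ values of $l$, then $q=0$.

It follows that for large $r$ the module $\mathcal W(r\theta)$ is generated by
\begin{equation}\label{gen}
k^n+\sum_{i<n}\alpha_ik^i,\qquad k^{n+1}+\sum_{i<n}\beta_ik^i,
\end{equation}
where $r^{n-i}\alpha_i$ and $r^{n+1-i}\beta_i$ are holomorphic in $1/r$ at zero. For arbitrary small $\alpha_i,\beta_i$, the functions \eqref{gen} generate a module whose quotient has the basis $1,\dots,k^{n-1}$. So $\mathcal D$ is smooth in these coefficients.

Let $\gamma=\alpha_{n-1}$. The ideal of $k^{n-1}(k+\gamma)$ has the generators $k^n+\gamma k^{n-1}$ and $k^{n+1}-\gamma^2k^{n-1}$. Their coefficients differ from those in \eqref{gen} by $r^{-2}$ times a constant vector, up to $O(r^{-3})$. Taylor's formula for $\mathcal D$ now gives \eqref{tail}, with $w$ a smooth function of $\tau_0+r\theta\in\mathcal T$. Off the axes, the breather parameters add only exponentially small terms.

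Since $J\psi$ is bounded (see the Appendix), the estimate given by \eqref{expo} remains valid where its right side is not small. We have proved the following theorem.

\begin{theorem}\label{thm:direct}
Let $\psi$ be a finite Darboux transform of a background.
\begin{itemize}
\item[(i)] If $\psi$ is a multi-breather, then for each sector cut out by the axes there is a background $u$ such that, throughout the sector,
\[
|J\psi(z)-Ju(z)|\le C\sum_j(1+|z|)^{n_j-1}\ee^{-2|h(z;P_j)|}.
\]
\item[(ii)] If every parameter is a breather or rogue parameter, then $\psi$ has an inverse-square tail in all but finitely many directions.
\end{itemize}
\end{theorem}

\section{The Weyl function of a solution without radiation}\label{s4}

From now on $\psi$ is any smooth solution on $\R^2$ with $\psi$ and $\psi_x$ bounded. Let $\mathcal G$ be the set of unit vectors $\theta$ for which $d(r\theta)=O(r^{-2})$. We assume that $\mathcal G$ is dense in the circle.

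\subsection{Jost solutions along a ray}
Fix $\theta\in\mathcal G$. For large $r$ put $\tau(r)=\pi(J\psi(r\theta))$, and extend $\tau$ smoothly to $r\ge0$. We shall repeatedly use the following observation.
\begin{itemize}
\item[(O)] Let $G$ be a smooth function near $\mathcal J$ which vanishes on $\mathcal J$. Then $G(J\psi(r\theta))=O(r^{-2})$. If \eqref{tail} holds, then $r^2G(J\psi(r\theta))$ is almost periodic up to $o(1)$.
\end{itemize}
The first statement is clear. By \eqref{nls}, $\tau'(r)$ is a smooth function of $J\psi(r\theta)$, and on $\mathcal J$ it equals the constant velocity of $r\mapsto\tau+r\theta$. So the difference of these velocities is $O(r^{-2})$, and $\tau(r)=\tau_\infty+r\theta+o(1)$ for some $\tau_\infty$. Under \eqref{tail} we then have
\[
r^2G(J\psi(r\theta))=DG\big(Ju_{\tau_\infty}(r\theta)\big)\,w(r)+o(1),
\]
which proves the second statement.

Let $P$ not be a branch point. Write a vector solution of \eqref{lax} on the ray as
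\[
v(r\theta)=\big[F(\tau(r);P),\,F(\tau(r);\hat P)\big]\,Y(r).
\]
For large $r$ the coefficient matrix of the equation for $Y$ is a smooth function of $J\psi(r\theta)$, and on $\mathcal J$ its value is given by \eqref{floquet}. By (O),
\begin{equation}\label{Y}
Y'=\big(\ii\diag(\Theta(\theta;P),\Theta(\theta;\hat P))+E\big)Y,\qquad E=O((1+r)^{-2}),
\end{equation}
locally uniformly in $P$.

Let $D_\theta=\{P\in\Gamma:h(\theta;P)\ge0\}$. This set is the closure of $\{h(\theta;\cdot)>0\}$, because $h(\theta;\cdot)$ is harmonic and, by \eqref{infty}, not constant. For $P\in D_\theta$ the number $\vartheta=\Theta(\theta;P)-\Theta(\theta;\hat P)$ has $\Im\vartheta\geq0$. As in Levinson's theorem \cite{CL}, iteration solves the Volterra equation
\begin{equation}\label{volterra}
X(r)=\begin{bmatrix}1\\0\end{bmatrix}-\int_r^\infty\diag\big(1,\ee^{\ii\vartheta(s-r)}\big)E(s)X(s)\,\dd s,
\qquad |X(r)-(1,0)^\T|\le \ee^{\int_r^\infty\|E\|}-1 .
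\end{equation}
Then $Y=\ee^{\ii r\Theta(\theta;P)}X$ solves \eqref{Y}. We call the corresponding $v$ the Jost solution, and let $m_\theta(P)\in\C\mathbb P^1$ be the line spanned by $v(0)$. Away from the branch points it has the following properties.
\begin{itemize}
\item[(J1)] $m_\theta$ is continuous on $D_\theta$. Where $h(\theta;P)>0$ it is holomorphic, and $|v(r\theta)|\asymp\ee^{-rh(\theta;P)}$. There $v$ is the only solution tending to zero on the ray, up to a factor, since Wronskians are constant.
\item[(J2)] If $h(\theta;P)=0$, then $m_\theta(P)\ne m_\theta(\hat P)$. If $\lambda$ is real, these two lines are orthogonal.
\end{itemize}
For the last statement, note that $\Phi$ is unitary and the eigenvectors of the anti-Hermitian matrix $L$ are orthogonal.

\subsection{Comparison of different rays}
Let $P\notin\mathcal N$ and $\theta\in\mathcal G$ with $h(\theta;P)>0$. The matrices $U,V$ are bounded on $\R^2$. Integrating along the segment from $r\theta$ to $z+r\theta'$, we find that the Jost solution satisfies
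\begin{equation}\label{near}
|v(z+r\theta')|\le C_z\exp\big(-rh(\theta;P)+Cr|\theta-\theta'|\big),
\end{equation}
where $C$ depends only on $\lambda$ and $\psi$. So $v$ also decays in the directions $\theta'$ with $|\theta-\theta'|<h(\theta;P)/C$.

Any two directions of $\mathcal G$ in the open half-circle $\{h(\cdot;P)>0\}$ can be joined by finitely many such steps inside $\mathcal G$. By (J1), all the corresponding lines $m_\theta(P)$ coincide. We denote this line by $m(P)$ and call $m$ the Weyl function. It is holomorphic on $\Gamma\setminus\mathcal N$. By \eqref{near}, a solution with $v(0)\in m(P)$ decays along every half-line with direction in the half-circle.

By continuity, $m=m_\theta$ at every point of $D_\theta$, other than a branch point, to which $m$ extends continuously.

Choose $\theta_1,\theta_2,\theta_3\in\mathcal G$ with $0$ in their convex hull. Since $h$ is linear in $z$,
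\begin{equation}\label{cover}
\Gamma=D_{\theta_1}\cup D_{\theta_2}\cup D_{\theta_3}.
\end{equation}
Together with the Casorati--Weierstrass theorem, this gives a removability criterion.
\begin{itemize}
\item[(R)] An isolated singularity of $m$ is removable if each $m_{\theta_i}$ has a limit there within $D_{\theta_i}$.
\end{itemize}

\subsection{Vanishing of the reflection}
By \eqref{infty}, $\dd\Omega/\dd p$ is a nonconstant meromorphic function on $\overline\Gamma$. Let $\mathcal Z$ be the finite set consisting of the branch points, the zeros of $\dd p$ and the critical points of $\dd\Omega/\dd p$. Near a point $P_0\in\mathcal N\setminus\mathcal Z$ we use $p$ as the coordinate, with $p_0=p(P_0)\in\R$. The function $\Im\Omega(p)$ is real analytic for real $p$. So either $P_0$ is isolated in $\mathcal N$, or $\mathcal N$ is locally the real $p$-axis. In the first case (R) applies.

In the second case $\Omega$ is real for real $p$, and $\Omega''\neq0$. Choose $\theta^\pm\in\mathcal G$ with $\pm(\theta^\pm_x+\theta^\pm_t\Omega'(p_0))>0$. For any $\theta$ we have
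\[
h(\theta;p)=\Im p\,\big(\theta_x+\theta_t\Omega'(p_0)+o(1)\big),\qquad p\to p_0 .
\]
So in a small disc around $p_0$ the sets $D_{\theta^\pm}$ are the closed upper and lower half-discs. Hence $m$ has continuous boundary values $m_{\theta^\pm}$ on the diameter.

Since $\Omega''\ne0$ and $\mathcal G$ is dense, for a dense set of points $p_1$ on the diameter there is $\theta\in\mathcal G$ with
\[
\theta_x+\theta_t\Omega'(p_1)=0 .
\]
This is a ray of the group velocity at $p_1$. For this direction,
\[
h(\theta;p)=\tfrac12\theta_t\Omega''(p_1)\Im(p-p_1)^2+O(|p-p_1|^3),\qquad \theta_t\ne0.
\]
This function is positive on two opposite diagonal segments ending at $p_1$, one in each half-disc. On both segments $m=m_\theta$, and $m_\theta$ is continuous at $p_1$. Therefore
\[
m_{\theta^+}(p_1)=m_\theta(p_1)=m_{\theta^-}(p_1).
\]
The two boundary values agree on a dense set, hence on the whole diameter. By Morera's theorem, $m$ is holomorphic in the disc.

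Thus $m$ is holomorphic off $\mathcal Z$. By (R) it is holomorphic on $\Gamma$ except possibly at the branch points.

\subsection{The points at infinity}
Fix $\theta\in\mathcal G$ and let $P\to\infty_+$ in $D_\theta$. Let $\delta Q(r)$ be the difference between the matrices $Q$ of $\psi(r\theta)$ and of $u_{\tau(r)}(0)$. By (O), both $\delta Q$ and $\delta Q'$ are $O((1+r)^{-2})$. By \eqref{infty}, the diagonal matrix in \eqref{Y} is $-\ii\theta_t\lambda^2\sigma_3+O(\lambda)$, and
\[
E=\ii\lambda\theta_t\,\delta Q+O((1+r)^{-2})
\]
uniformly in $\lambda$.

Substitute $Y=(\I+\sigma_3\delta Q/(2\lambda))\widetilde Y$. Since $[\sigma_3,\sigma_3\delta Q/2]=\delta Q$, the term of order $\lambda$ cancels. We obtain \eqref{Y} with a new error $E$ which is holomorphic at $\lambda=\infty$ and uniformly $O((1+r)^{-2})$. In particular $E$ converges in $L^1(0,\infty)$ to a matrix $E^\infty$, while $|\vartheta|\to\infty$.

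Consider \eqref{volterra} for the new system. The vector $X$ is bounded and $|X_1'|\le C(1+r)^{-2}$. Approximate $E^\infty_{21}$ in $L^1$ by compactly supported $C^1$ functions and integrate by parts. This shows that
\[
\int_r^\infty\ee^{\ii\vartheta(s-r)}E_{21}X_1\,\dd s\to0
\]
uniformly in $r$. Gronwall's inequality then gives $\sup|X_2|\to0$, and so $X_1(0)\to\exp(-\int_0^\infty E_{11}^\infty)\ne0$. Hence $m_\theta(P)$ tends to the first coordinate axis. At $\infty_-$ it tends to the second one. Applying (R) once more, we obtain the following theorem.

\begin{theorem}\label{thm:weyl}
If $\mathcal G$ is dense, then $m$ extends to a holomorphic map from $\overline\Gamma$ minus the branch points to $\C\mathbb P^1$. It agrees with $m_\theta$ on $D_\theta$ for every $\theta\in\mathcal G$.
\end{theorem}

\section{The Weyl function at the branch points}\label{s5}

We now assume that $\psi$ has an inverse-square tail in a dense set of directions, and use only such directions. Fix a branch point $\lambda_*$. Write the solution on the ray as $v=\ee^{\ii\omega r}[F_e,F_o]Y$, with the notation \eqref{branch} and $\tau=\tau(r)$. By (O),
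\begin{equation}\label{Yb}
Y'=\left(\frac{\kappa(k)}k\begin{bmatrix}0&1\\-k^2&0\end{bmatrix}+E(r;\lambda)\right)Y,\qquad E,\ \partial_\lambda E=O((1+r)^{-2}).
\end{equation}
In the basis $(1,\pm\ii k)^\T$ this is \eqref{Y}, with an error $O(|k|^{-1}(1+r)^{-2})$. So \eqref{volterra} gives, for the Jost solution,
\begin{equation}\label{far}
\ee^{-\ii\kappa r}(Y_1,\,Y_2/k)=(1,\ii)+O\big(1/(|k|r)\big),\qquad |k|r\ge1 .
\end{equation}
Below, $\dist$ denotes the spherical distance on $\C\mathbb P^1$.

\subsection{Branch points which are not regular}
Here $\kappa/k=O(k^2)$. Fix a large $s$. At $r=s/|k|$ we have $Y_2/Y_1=\ii k+O(|k|/s)$. The first term in \eqref{Yb} has integral $O(s|k|)$ over $[0,s/|k|]$. So the transfer matrix over this interval, which is even in $k$, converges to an invertible matrix as $k\to0$.

Hence $m_\theta$ has a limit, and the singularity is removable by (R). On the curves $h(\theta;k)=0$ both $k$ and $-k$ lie in $D_\theta$, and we get $\dist(m(k),m(-k))\asymp|k|$.

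\subsection{Reduction to Bessel's equation}
Let the branch point be regular, and take $\theta$ with $\kappa'(0)\ne0$. We use $k=\kappa$ as the local coordinate, so that $D_\theta=\{\Im k\ge0\}$.

By (O), the function $r^2E_{21}(r;\lambda_*)$ has a mean value $c$. Therefore
\[
\beta(r):=r\int_r^\infty E_{21}(s;\lambda_*)\,\dd s-c\longrightarrow0 .
\]
Put $Z=(Y_1,\,rY_2+\beta Y_1)^\T$. Using $r\beta'=\beta+c-r^2E_{21}(r;\lambda_*)$, we obtain for $r\geq1$
\begin{equation}\label{Z}
rZ'=\left(\begin{bmatrix}0&1\\c-k^2r^2&1\end{bmatrix}+\varepsilon(r)+O(k^2)\right)Z,
\end{equation}
where $\varepsilon(r)\to0$ and $\varepsilon$ is independent of $k$. Define
\begin{equation}\label{nu}
\nu=\sqrt{c+1/4},\qquad \Re\nu\ge0 .
\end{equation}

Let $k=\rho\zeta$ and $r=s/\rho$, where $\rho\to0$ and $\zeta$ stays in a compact subset of $\{\Im\zeta\ge0,\ \zeta\ne0\}$. By \eqref{far} and \eqref{Z}, the Jost solutions are locally bounded in $s>0$. Every limit has the form $(f,sf')^\T$, where $f''=(cs^{-2}-\zeta^2)f$ and $f\sim\ee^{\ii\zeta s}$ at infinity. This determines $f$. So, locally uniformly in $s$ and $\zeta$,
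\begin{equation}\label{bessel}
Z(s/\rho)\to(f,sf')^\T,\qquad f(s)=(-2\ii\zeta s/\pi)^{1/2}K_\nu(-\ii\zeta s).
\end{equation}
We use the expansions of the Bessel function $K_\nu$ at zero from \cite[Chapter 10]{DLMF}.

\subsection{The case $\Re\nu>0$}\label{s53}
Here $sf'/f\to\frac12-\nu$ as $s\to0$, uniformly for $|\zeta|=1$. The function $\chi=Z_2/Z_1-\frac12+\nu$ satisfies
\begin{equation}\label{riccati}
r\chi'=2\nu\chi-\chi^2-k^2r^2+\varepsilon_0+\varepsilon_1\chi+\varepsilon_2\chi^2,\qquad \varepsilon_i=o(1)+O(k^2).
\end{equation}
Fix a small $\eta>0$, then a small $\delta>0$, and then a large $r_0$. For small $k$, \eqref{bessel} gives $|\chi|<\eta$ at $r=\delta/|k|$. For $r_0\le r\le\delta/|k|$ we have $(|\chi|^2)'>0$ on the circle $|\chi|=\eta$. Going backwards in $r$, we conclude that $|\chi|\le\eta$ on this whole interval.

Letting $k\to0$ along a subsequence, we obtain a solution $\chi_0$ for $k=0$ with $|\chi_0|\le\eta$ on $[r_0,\infty)$. Subtraction gives
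\[
r(\chi-\chi_0)'=(2\nu+O(\eta))(\chi-\chi_0)+O(k^2r^2).
\]
Integrating back from $\delta/|k|$, we find $\chi(r_0)-\chi_0(r_0)=O(|k|^{\gamma})$ with $\gamma=\min(\Re\nu,1)$. The transfer matrix from $r_0$ to $0$ is holomorphic in $\lambda$. So $m_\theta$ has a limit $m_\theta(0)$, and
\begin{equation}\label{rate}
\dist(m_\theta(k),m_\theta(0))=O(|k|^\gamma).
\end{equation}

For real $k$, the functions $\chi(r;k)$ and $\chi(r;-k)$ solve the same equation \eqref{riccati}. At $r=\delta/|k|$ their difference has a nonzero limit, because the two Bessel solutions are independent. The logarithmic derivative of this difference is $(2\nu+O(\eta))/r$. Since $\eta$ is arbitrary,
\begin{equation}\label{order}
\dist(m_\theta(k),m_\theta(-k))=|k|^{2\Re\nu+o(1)},\qquad k\to0,\quad k\in\R .
\end{equation}

\subsection{The case $\Re\nu=0$ does not occur}
We call a direction with $\Re\nu=0$ oscillatory, and first describe $m_\theta$ for such a direction. The matrix
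\[
C_*=\begin{bmatrix}-1/2&1\\c&1/2\end{bmatrix}
\]
has the purely imaginary eigenvalues $\pm\nu$. Let $G(r,r')$ be the propagator of $r\,\dd/\dd r=C_*+\varepsilon(r)$. For every $\eta>0$,
\[
\|G(r,r')\|\le C_\eta\max(r/r',r'/r)^\eta,\qquad r,r'\ge1.
\]
By \eqref{Z}, the vector $\Xi(r)=G(1/\rho,r)(\rho r)^{-1/2}Z(r)$ satisfies $r\Xi'=O(\rho r)\,\Xi$ for $1\le r\le1/\rho$. Thus $\Xi(1)=(\I+O(s))\,\Xi(s/\rho)$ for $\rho\le s\le1$. By \eqref{bessel},
\[
\Xi(s/\rho)\to s^{-C_*-1/2}(f,sf')^\T\qquad(\rho\to0).
\]
As $s\to0$, up to $O(s^{5/2}\log s)$ the function $f$ equals
\[
c_+(\zeta s)^{1/2+\nu}+c_-(\zeta s)^{1/2-\nu}\quad(\nu\ne0),\qquad (\zeta s)^{1/2}\big(c_1\log(\zeta s)+c_0\big)\quad(\nu=0),
\]
where $c_\pm$ and $c_1$ are nonzero. The expansion may be differentiated. Let $\rho\to0$ and then $s\to0$. We see that the line of $\Xi(1)$ converges to a fixed M\"obius image of
\[
\mu(\zeta)=\zeta^{2\nu}\quad(\nu\neq0),\qquad \mu(\zeta)=\log\zeta\quad(\nu=0).
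\]
Returning to $r=0$, we obtain
\begin{equation}\label{osc}
m_\theta(\rho\zeta)=M_\rho\big(\mu(\zeta)+o(1)\big)
\end{equation}
for M\"obius maps $M_\rho$ whose inverses have Lipschitz constants $\rho^{-o(1)}$. The transfer matrix from $1$ to $0$ varies by $O(\rho^2)$ with $\zeta$, and this is absorbed in the $o(1)$.

Suppose now that $\theta_1$ is oscillatory. Choose $\theta_2,\theta_3$ with $\kappa'(0)\ne0$ so that \eqref{cover} holds. In a common coordinate $k$, write $\kappa_i=a_ik+O(k^3)$. Inside the annulus $1\le|\zeta|\le2$, the sets $\rho^{-1}D_{\theta_i}$ converge to the half-annuli $H_i=\{\Im(a_i\zeta)\ge0\}$. For an oscillatory $\theta_i$ we write $M_{i,\rho}$ and $\mu_i(\zeta)$ for the map $M_\rho$ and the function $\mu(a_i\zeta)$. Each $\mu_i$ is finite-to-one on $H_i$.

Fix $j\in\{2,3\}$. Every small circle $|k|=\text{const}$ meets $D_{\theta_1}\cap D_{\theta_j}$. Indeed, the odd function $h(\theta_1;\cdot)$ vanishes at two opposite points of the circle, and one of them lies in $D_{\theta_j}$. Use infinitely many radii in $[1,2]$ and pass to a sequence $\rho\to0$. We can then choose three points of $\rho^{-1}(D_{\theta_1}\cap D_{\theta_j})$ which converge to points where $\mu_1$ takes three distinct values. If $\theta_j$ is oscillatory, we can arrange the same for $\mu_j$.

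If $\theta_j$ were not oscillatory, \eqref{rate} would show that the three values of $M_{1,\rho}^{-1}m(\rho\zeta)$ approach each other. This contradicts \eqref{osc}. So $\theta_2$ and $\theta_3$ are both oscillatory. Moreover $M_{1,\rho}^{-1}M_{j,\rho}$ converges to a M\"obius map $N_j$, since it sends three points with distinct limits to three points with distinct limits. Let $N_1$ be the identity.

The function $M_{1,\rho}^{-1}m(\rho\zeta)$ is meromorphic on the annulus, and is within $o(1)$ of $N_i\mu_i$ on $\rho^{-1}D_{\theta_i}$. It maps a small disc around any point $\zeta_0$ to a connected set. So the values $N_i\mu_i(\zeta_0)$, for those $i$ with $\zeta_0\in H_i$, all coincide. Hence the function converges uniformly to a single-valued meromorphic function on the annulus, which equals $\mu_1$ on $H_1$. But neither $\log\zeta$ nor $\zeta^{2\nu}$, with $\nu\ne0$ imaginary, has such a continuation. This is a contradiction.

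Section \ref{s53} therefore applies to every direction under consideration, and the singularity is removable by (R). In a local coordinate on $\C\mathbb P^1$, the odd function $m(k)-m(-k)$ vanishes to an odd order, which is given by \eqref{order}. If $r^2d(r\theta)\to0$, then $c=0$ and $\nu=\frac12$. This proves the following theorem.

\begin{theorem}\label{thm:branch}
If $\psi$ has an inverse-square tail in a dense set of directions, then $m$ is holomorphic on all of $\overline\Gamma$. At each branch point $\dist(m(k),m(-k))\asymp|k|^{2n+1}$ for an integer $n\ge0$. If the branch point is not regular, then $n=0$. If it is regular, then $n=\Re\nu-\frac12$ for every tail direction with $\kappa'(0)\ne0$. In particular $n=0$ if $r^2d(r\theta)\to0$ for one such direction.
\end{theorem}

\section{Classification of multi-breathers and rogue waves}\label{s6}

We keep the assumption of Theorem \ref{thm:branch}, and recover the Darboux transformations from $m$.

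\subsection{A polynomial Lax matrix}
Let $K_0(\lambda)$ be the matrix with the eigenvalue $-\ii y$ on $m(P)$ and the eigenvalue $\ii y$ on $m(\hat P)$. It is invariant under $P\mapsto\hat P$, so it is rational in $\lambda$. It is traceless, with $\det K_0=R$. By (J2) it is finite and anti-Hermitian on the real axis, so that $K_0(\lambda^*)^\dag=-K_0(\lambda)$. Moreover
\[
\|K_0(\lambda)\|\asymp |y|\,/\dist(m(P),m(\hat P)).
\]
Let $S$ be the monic least common denominator of its entries. Then $S$ is real and has no real zeros, and $SK_0$ is a polynomial matrix which never vanishes.

At a branch point, $S$ vanishes to the order $n$ of Theorem \ref{thm:branch}. At any other zero of $S$ we have $m(P)=m(\hat P)$. By (J2) and Theorem \ref{thm:weyl}, this forces $h(\theta;P)\ne0$ for all $\theta\in\mathcal G$. So every zero of $S$ in $\C_+$ is either a rogue parameter, or a breather parameter whose axis has no direction in $\mathcal G$.

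Define
\[
K(z;\lambda)=\Phi(z;\lambda)\,S(\lambda)K_0(\lambda)\,\Phi(z;\lambda)^{-1}.
\]
It satisfies $K_x=[U,K]$ and $K_t=[V,K]$, and it is entire in $\lambda$ of order at most two. We claim that it is a polynomial for each $z$.

Let $\Im\lambda$ be large, with $\Im\lambda\geq2\sup|\psi|$. By \eqref{infty}, $\Im p\ne0$. By \eqref{near}, one eigenline of $K(z;\lambda)$ consists of solutions tending to zero as $x\to+\infty$ at fixed $t$. The other consists of solutions tending to zero as $x\to-\infty$. For any solution of $v_x=Uv$, both $4|v_1|^2-|v_2|^2$ and $|v_1|^2-4|v_2|^2$ are nondecreasing in $x$, since their derivatives are at least $(8\Im\lambda-10|\psi|)|v_1v_2|$. So $|v_1|\le|v_2|/2$ on the first line and $|v_2|\le|v_1|/2$ on the second.

It follows that $\|K(z;\lambda)\|\le C|Sy|$ for large $\Im\lambda$, and by symmetry for large $-\Im\lambda$. The Phragm\'en--Lindel\"of theorem gives a polynomial bound in the remaining horizontal strip. This proves the claim.

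\subsection{Removal of the zeros}
Let $\lambda_1\in\C_+$ be a zero of $S$. The matrix $K(z;\lambda_1)$ is nilpotent and nonzero, and its kernel is spanned by a solution $v$ of \eqref{lax}. In the orthonormal basis with first vector $v/|v|$, write
\[
K=\begin{bmatrix}K_{11}&K_{12}\\K_{21}&-K_{11}\end{bmatrix},\qquad K_{11}(\lambda_1)=0,\quad K_{12}(\lambda_1)\ne0 .
\]
Since $\det K=S^2R$, the entry $K_{21}$ vanishes at $\lambda_1$ to order at least two. In this basis the Darboux matrix \eqref{dt} is $T=\diag\big(\frac{\lambda-\lambda_1}{\lambda-\lambda_1^*},1\big)$. Therefore
\[
\widetilde K=\frac{TKT^{-1}}{(\lambda-\lambda_1)(\lambda-\lambda_1^*)}
\]
is holomorphic and nonzero at $\lambda_1$, and by symmetry at $\lambda_1^*$. It has the same properties as $K$, for the transformed solution and with $S$ divided by $(\lambda-\lambda_1)(\lambda-\lambda_1^*)$.

After $\frac12\deg S$ steps we reach a solution with a polynomial Lax matrix of determinant $R$. This matrix is anti-Hermitian for real $\lambda$, so its degree is $g+1$. By the $x$-equation its leading coefficient commutes with $\sigma_3$, and so equals $\pm\ii\sigma_3$. Up to sign the matrix belongs to $\mathcal T$, and the solution is a background by (F3).

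Each step is inverted by an elementary Darboux transformation with the same parameter (see the Appendix). So $\psi$ is a Darboux transform of a background, and its parameters are the zeros of $S$ in $\C_+$, counted with multiplicity. If $r^2d\to0$ in a dense set of directions, then by Theorem \ref{thm:branch} no branch point is among them. Combining this with Theorem \ref{thm:direct}, we arrive at our two main theorems.

\begin{theorem}\label{thm:breather}
Fix a finite-gap torus $\mathcal T$ of any genus $g\geq0$. Let $\psi$ be a smooth solution of \eqref{nls} on $\R^2$ with $\psi$ and $\psi_x$ bounded. The following are equivalent.
\begin{itemize}
\item[(a)] $\psi$ is a multi-breather on a background from $\mathcal T$.
\item[(b)] Finitely many lines through the origin cut the plane into sectors, and for each sector there is a background $u$ such that $J\psi-Ju$ decays exponentially in all its closed subsectors.
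\item[(c)] $r^2d(r\theta)\to0$ as $r\to\infty$, for a dense set of directions $\theta$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:mixed}
Under the same assumptions on $\mathcal T$ and $\psi$, the following are equivalent.
\begin{itemize}
\item[(a)] $\psi$ is obtained from a background by finitely many Darboux transformations at breather and rogue parameters, with arbitrary multiplicities.
\item[(b)] $\psi$ has an inverse-square tail in all but finitely many directions.
\item[(c)] $\psi$ has an inverse-square tail in a dense set of directions.
\end{itemize}
In this case the parameters can be chosen so that no axis contains a ray along which $d=O(r^{-2})$. With this choice, a rogue parameter occurs $\Re\nu-\frac12$ times, where $\nu$ is computed by \eqref{nu} from the tail along any one tail direction with $\kappa'(0)\neq0$.
\end{theorem}

\subsubsection*{Example 1: The elliptic backgrounds}
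Let $g=1$, and let $\psi$ satisfy condition (c) of Theorem \ref{thm:breather}. If $S$ has simple zeros, the matrix $A$ in \eqref{gbdt} can be taken diagonal. Then \eqref{gbdt} is the formula which is evaluated in theta functions in \cite[Theorem 3]{FLT}, up to the symmetries of the NLSE. Multiple zeros give its confluent forms. By Remark \ref{r:reg}, both branch points in $\C_+$ are rogue parameters. So Theorem \ref{thm:mixed} covers the rogue waves of all orders $(n_1,n_2)$ in \cite[Theorem 5]{FLT}, together with their superpositions with breathers.

\subsubsection*{Example 2: A single moving structure}
Suppose that $|x-Vt|^2d(x,t)\to0$ as $|x-Vt|\to\infty$, uniformly in $t\in\R$, for some real number $V$. Then condition (c) of Theorem \ref{thm:breather} holds in all directions off the line $x=Vt$, and this line is the only possible axis. Hence $\psi$ is a bound state of finitely many breathers, all of velocity $V$. No periodicity or recurrence in time has been assumed.

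\subsubsection*{Example 3: Sharpness of the rate}
Take a rogue parameter $\lambda_*$, which exists by Remark \ref{r:reg}. Apply one Darboux transformation to $u_\tau$, using a solution which is not a multiple of \eqref{floquet}. By Theorem \ref{thm:direct}, $d=O(r^{-2})$ in all but finitely many directions.

The matrix $T(z;\lambda)$ is bounded in $z$, so $m(P)$ is spanned by $T(0;\lambda)F(\tau;P)$. At $\lambda_*$ the matrix $T$ has rank one and does not annihilate $F$. Hence $m(k)=m(0)+O(k^2)$, and $n\ge1$. By Theorem \ref{thm:branch}, $r^2d$ tends to zero in at most two directions, so this solution is not a multi-breather. Thus $o(r^{-2})$ cannot be replaced by $O(r^{-2})$ in Theorem \ref{thm:breather}, for any torus $\mathcal T$.

\begin{remark}
The torus need not be the same on all rays. Suppose finitely many tori $\mathcal T_i$ are given, and that along each ray of a dense set the distance to one of them is $O(r^{-2})$. For a ray belonging to $\mathcal T_i$, \eqref{Y} and \eqref{volterra} give $r^{-1}\log\|\Phi(r\theta;\lambda)\|\to|h_i(\theta;P)|$ off the branch points. The left side is Lipschitz in $\theta$, uniformly in $r$. If more than one torus occurs, some direction $\theta$ is a limit of directions belonging to two tori $\mathcal T_i\ne\mathcal T_j$. Then $|h_i(\theta;\cdot)|=|h_j(\theta;\cdot)|$, so locally $\dd\Theta_i=\pm\dd\Theta_j$. These differentials have the form $q_i\,\dd\lambda/\sqrt{R_i}$ with nonzero polynomials $q_i$. Since $R_i$ and $R_j$ are monic and have simple zeros, $R_i=R_j$, a contradiction.
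\end{remark}

\section{Conclusion and Discussion}\label{s7}

We have characterized the multi-breathers on finite-gap backgrounds, and their superpositions with rogue waves, by their behaviour at infinity in the $(x,t)$ plane. On elliptic backgrounds, this shows that the family of \cite{FLT}, completed by its confluent and mixed cases, contains every bounded solution with this behaviour.

Some questions are not answered here. If we assume only $d=O(r^{-2})$, Theorem \ref{thm:weyl} confines the singularities of $m$ to the branch points, but we do not classify these singularities. We expect that infinitely many breathers can accumulate there. Our theorems also do not characterize Darboux transforms at points of $\mathcal N$ other than the regular branch points. Finally, the proof uses the boundedness of $\psi$ and $\psi_x$, and we do not know how far this assumption can be weakened.

\appendix
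\section{Darboux transformation}

\subsection*{The elementary transformation}
Let $\lambda_1\in\C_+$, let $v\ne0$ solve \eqref{lax} at $\lambda_1$, and put $\Pi=vv^\dag/|v|^2$. Define
\begin{equation}\label{dt}
T=\I-\frac{\lambda_1-\lambda_1^*}{\lambda-\lambda_1^*}\,\Pi,\qquad \widetilde\psi=\psi-2(\lambda_1-\lambda_1^*)\Pi_{12}.
\end{equation}
Then $\widetilde\psi$ solves \eqref{nls}, and its fundamental matrix is the entire function $T(z;\lambda)\Phi(z;\lambda)T(0;\lambda)^{-1}$; see \cite{MS} and \cite[Appendix A]{FLT}. The derivative $\Pi_x$ is a polynomial in $\Pi$ and $Q$. So all $x$-derivatives of $\widetilde\psi$ are bounded if those of $\psi$ are.

The matrix $T(z;\lambda_1)\Phi(z;\lambda_1)$ solves the new Lax pair at $\lambda_1$, and its image is $v^\perp$. The transformation \eqref{dt} built from this line has the projector $\I-\Pi$. Its product with $T$ is the scalar $(\lambda-\lambda_1)/(\lambda-\lambda_1^*)$, so it takes $\widetilde\psi$ back to $\psi$.

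\subsection*{The multi-fold transformation}
Let $\Delta$ be a finite union of disjoint discs in $\C_+$, and let $\mathcal O$ be the ring of holomorphic functions on $\Delta$. Let $W\subset\mathcal O^2$ be a module of row vectors of finite codimension $N$. Identify $\mathcal O^2/W$ with the space of rows of length $N$. Multiplication by $\lambda$ becomes right multiplication by a matrix $A$ with spectrum in $\Delta$. Let $B$ be the $2\times N$ matrix whose rows are the classes of $(1,0)$ and $(0,1)$. These rows generate the quotient, so the matrix $M$ defined by
\[
\ii M=\int_0^\infty\ee^{-\ii A^\dag s}B^\dag B\,\ee^{\ii As}\,\dd s
\]
is invertible. It satisfies $MA-A^\dag M=B^\dag B$. Put
\begin{equation}\label{gbdt}
T=\I-BM^{-1}(\lambda-A^\dag)^{-1}B^\dag,\qquad \psi=u-2\,(BM^{-1}B^\dag)_{12}.
\end{equation}
We use the following two known facts.
\begin{itemize}
\item $T$ is unitary for real $\lambda$, its determinant is $\det(\lambda-A)/\det(\lambda-A^\dag)$, and its rows generate $W$ \cite{BGR}.
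\item Let $u$ solve \eqref{nls}, and let $B$ evolve by
\[
B_x=-\ii\sigma_3BA+\ii QB,\qquad B_t=B_xA+V_0B,
\]
with $Q,V_0$ taken from $u$. Then $\psi$ solves \eqref{nls}, and $T$ transforms the Lax pair of $u$ into that of $\psi$ \cite{Sa}.
\end{itemize}
This evolution is $B(z)=\frac1{2\pi\ii}\oint\Phi(z;\lambda)B(0)(\lambda-A)^{-1}\dd\lambda$. It is equivalent to $W(z)\Phi(z;\cdot)=W(0)$.

A product of elementary matrices \eqref{dt} coincides with the matrix \eqref{gbdt} of the module generated by its rows. Indeed, the quotient of the two matrices is holomorphic and invertible in the closed upper half-plane, unitary on the real axis, and equal to $\I$ at infinity. By reflection it is identically $\I$. The modules of the product also satisfy $W(z)\Phi(z;\cdot)=W(0)$, because $T(z)\Phi(z)T(0)^{-1}$ is entire with determinant one.

Finally, \eqref{gbdt} and the equation for $B_x$ show that $J\psi(z)$ is a smooth function of $A$, $B(z)$ and the point of $\mathcal T$ reached at $z$. In both families of modules used in Section \ref{s3}, the quotient has a fixed monomial basis, and $A,B$ depend smoothly on the coefficients of the generators and on that point. This is the smoothness of $\mathcal D$ used in \eqref{flow}.

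\begin{thebibliography}{99}
\bibitem{BGR} J. A. Ball, I. Gohberg and L. Rodman, \emph{Interpolation of Rational Matrix Functions}, Birkh\"auser, 1990.
\bibitem{BBEIM} E. D. Belokolos, A. I. Bobenko, V. Z. Enol'skii, A. R. Its and V. B. Matveev, \emph{Algebro-Geometric Approach to Nonlinear Integrable Equations}, Springer, 1994.
\bibitem{BJT} M. Bertola, R. Jenkins and A. Tovbis, \emph{Partial degeneration of finite gap solutions to the Korteweg--de Vries equation: soliton gas and scattering on elliptic backgrounds}, Nonlinearity 36 (2023), 3622--3660.
\bibitem{CP} J. Chen and D. E. Pelinovsky, \emph{Rogue periodic waves of the focusing nonlinear Schr\"odinger equation}, Proc. R. Soc. A 474 (2018), 20170814.
\bibitem{CPW} J. Chen, D. E. Pelinovsky and R. E. White, \emph{Rogue waves on the periodic wave background in the focusing nonlinear Schr\"odinger equation}, arXiv:1905.11638.
\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.
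\bibitem{CF} R. C\^ote and X. Friederich, \emph{On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations}, arXiv:2006.10987.
\bibitem{EMT} I. Egorova, J. Michor and G. Teschl, \emph{Soliton solutions of the Toda hierarchy on quasi-periodic backgrounds revisited}, Math. Nachr. 282 (2009), 526--539.
\bibitem{FLT} B.-F. Feng, L. Ling and D. A. Takahashi, \emph{Multi-breathers and high order rogue waves for the nonlinear Schr\"odinger equation on the elliptic function background}, arXiv:1812.04212.
\bibitem{Fo} A. S. Fokas, \emph{A unified transform method for solving linear and certain nonlinear PDEs}, Proc. R. Soc. A 453 (1997), 1411--1443.
\bibitem{Fr} X. Friederich, \emph{Non dispersive solutions of the generalized KdV equations are typically multi-solitons}, arXiv:2007.01577.
\bibitem{GH} F. Gesztesy and H. Holden, \emph{Soliton Equations and Their Algebro-Geometric Solutions, Vol.~I}, Cambridge University Press, 2003.
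\bibitem{HKS} L. Hauswirth, M. Kilian and M. U. Schmidt, \emph{Finite type minimal annuli in $\mathbb S^2\times\mathbb R$}, arXiv:1210.5606.
\bibitem{LS} L. Ling and X. Sun, \emph{Elliptic-rogue waves and modulational instability in nonlinear soliton equations}, arXiv:2307.06696.
\bibitem{LW} Y. Liu and J. Wei, \emph{A complete classification of finite Morse index solutions to elliptic sine-Gordon equation in the plane}, arXiv:1806.06921.
\bibitem{MS} V. B. Matveev and M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.
\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
\bibitem{Pr} E. Previato, \emph{Hyperelliptic quasi-periodic and soliton solutions of the nonlinear Schr\"odinger equation}, Duke Math. J. 52 (1985), 329--377.
\bibitem{Sa} A. L. Sakhnovich, \emph{Generalized B\"acklund--Darboux transformation: spectral properties and nonlinear equations}, J. Math. Anal. Appl. 262 (2001), 274--306.
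\bibitem{SW} G. Segal and G. Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985), 5--65.
\bibitem{SF} C. Shi and B.-F. Feng, \emph{Soliton solutions on elliptic backgrounds via reductions of the KP--Toda hierarchy}, arXiv:2612.02722.
\end{thebibliography}

\end{document}
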